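# No two alike: ultrapowers of the reals and of arithmetic can determine the ultrafilter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that it is consistent with ZFC that every ultrapower over $\omega$ of the real field, or of the natural numbers, is rigid and determines its ultrafilter up to isomorphism.

## Contents

**§1. All ultrafilters on $\omega$ can be told apart.** In a generic extension with $2^{\aleph_0}=\aleph_2$, every isomorphism between ultraproducts of subfields of $\mathbb R$ comes from a permutation of $\omega$. Any countable structure which interprets an ordered field then has a different ultrapower for each isomorphism class of ultrafilters. We isolate the property $(\star)$ of the extension on which this depends.

**§2. Isomorphisms of ordered fields.** We derive the theorem from $(\star)$, without further forcing.

**§3. The forcing.** We obtain $(\star)$ by a creature forcing over a model of CH.

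## §0. Introduction

Under the continuum hypothesis an ultrapower over $\omega$ keeps no trace of the ultrafilter. Erdős, Gillman and Henriksen [EGH] showed that all the hyperreal fields $\mathbb R^\omega/\mathcal U$ are then isomorphic. Keisler's theorem [Ke] gives the same for any structure of size at most $2^{\aleph_0}$ in a countable language. These ultrapowers are saturated, and have many automorphisms.

Without CH some information survives. Roitman [Ro] obtained nonisomorphic hyperreal fields consistently, and Dow [Do] obtained them from the failure of CH alone. In that case every unstable countable structure has $2^{2^{\aleph_0}}$ nonisomorphic ultrapowers, by Farah and Shelah [FS], extending [KSTT]. These theorems construct particular ultrafilters which some invariant can separate. They do not say whether an arbitrary ultrafilter can be recovered from its ultrapower.

Shelah [Sh326] found two ways to obstruct isomorphisms. The first works for all ultrafilters at once, and separates two specially chosen graphs by a saturation property; see also Goto [Go]. The second builds one special ultrafilter. In [Sh405] and [Sh509] it was developed to produce an ultrafilter for which all isomorphisms are coordinatewise, between ultraproducts of discrete valuation rings and of structures with the strong independence property respectively. Such ultrafilters underlie the rigidity theorems of [LT] and [DT]. In those models, however, other ultrafilters still give saturated ultrapowers of all countable structures, by [Go].

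We obtain a model in which *all* isomorphisms are controlled for *all pairs* of ultrafilters. There, $\mathbb R^\omega/\mathcal U$ and $\mathbb N^\omega/\mathcal U$ have no nontrivial automorphisms, and each of them determines $\mathcal U$ up to a permutation of $\omega$. No further separation is possible, since a permutation always induces an isomorphism. Thus ZFC does not prove that two nonisomorphic ultrafilters on $\omega$ can have the same hyperreal field, or that some such field has a nontrivial automorphism. As far as we know, both questions were open.

In [Sh405] Shelah asks which pairs of countable models have no isomorphic ultrapowers over $\omega$ in some forcing extension. For archimedean ordered fields the answer is: all nonisomorphic pairs. This gives o-minimal examples, whereas those of [Sh326] rely on the independence property. We do not solve the general problem. In particular our argument does not apply to pure linear orders.

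The forcing uses the lim inf creatures, halving and rapid reading of [RS1] and [KS], and the scheme of 3.4–3.5 follows [FGKS]. Our ranks are relatives of the logarithmic measures of [Sh326]. The word "prism" and the general form of $(\star)$ come from the covering property axiom [CP]; compare also [RS2]. In §2, Lemma 2.2 is a pigeonhole argument familiar from sum–product theory. Proposition 2.6 combines self-correction in the manner of [BLR] with Hyers' doubling argument [Hy].

## §1. All ultrafilters on $\omega$ can be told apart

All ultrafilters are nonprincipal and on $\omega$. We put $h(\mathcal W)=\{A:h^{-1}(A)\in\mathcal W\}$. We write $\mathcal U\cong\mathcal W$ if $h(\mathcal W)=\mathcal U$ for some $h$ which is one-to-one on a set in $\mathcal W$; such an $h$ can be taken to be a permutation.

Archimedean ordered fields are identified with subfields of $\mathbb R$. For any ordered field $E$, let $\operatorname{st}(E)\subseteq\mathbb R$ be the field of standard parts of its finite elements.

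**1.1 Theorem.** *Suppose $V\models\mathrm{CH}$. There is a proper, $\omega^\omega$-bounding forcing notion $\mathbb P$ of size $\aleph_2$, with the $\aleph_2$-chain condition, which makes $2^{\aleph_0}=\aleph_2$ and forces the following.*

*Let $E_n,E'_k$ be ordered fields, each archimedean or of cardinality less than $2^{\aleph_0}$. Let $\mathcal U,\mathcal W$ be any ultrafilters, and let*
$$\Phi:\prod_nE_n/\mathcal U\longrightarrow\prod_kE'_k/\mathcal W$$
*be an isomorphism of ordered fields. Then there is a map $h$, one-to-one on a set in $\mathcal W$, with $h(\mathcal W)=\mathcal U$, such that:*

*(i) $\operatorname{st}(E'_k)=\operatorname{st}(E_{h(k)})$ for $\mathcal W$-most $k$.*

*(ii) If the $E_n$ are archimedean, then $E'_k=E_{h(k)}$ for $\mathcal W$-most $k$, and $\Phi(a/\mathcal U)=(a\circ h)/\mathcal W$ for all $a$.*

**1.2 Corollary.** *The following hold in this extension, for all $\mathcal U$ and $\mathcal W$.*

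*(a) Let $M$ be $\mathbb R,\mathbb Q,\mathbb Z$ or $\mathbb N$, with addition and multiplication. Then $M^\omega/\mathcal U$ has no nontrivial automorphism, and $M^\omega/\mathcal U\cong M^\omega/\mathcal W$ if and only if $\mathcal U\cong\mathcal W$.*

*(b) Distinct real closed subfields of $\mathbb R$ have no isomorphic ultrapowers over $\omega$.*

*(c) Let $M,N$ be structures of cardinality less than $2^{\aleph_0}$, and suppose that $M$ interprets an ordered field, with parameters allowed. If $M^\omega/\mathcal U\cong N^\omega/\mathcal W$, then $\mathcal U\cong\mathcal W$.*

*Proof.* We use the standard fact [CN] that
$$h(\mathcal W)=\mathcal W\ \text{ implies }\ h(k)=k\text{ for $\mathcal W$-most }k.\tag{1}$$
In (a) and (b) the order is definable, and isomorphisms between ultrapowers of $\mathbb N$ or $\mathbb Z$ extend to the ultrapowers of $\mathbb Q$. So 1.1(ii) applies.

In (c) the isomorphism takes the parameters to a tuple $(\bar d_k)/\mathcal W$. For $\mathcal W$-most $k$, the same formulas with parameters $\bar d_k$ interpret an ordered field $E'_k$ in $N$. Apply 1.1 to these fields. ∎

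**1.3 Remark.** Part (c) covers all countable models of arithmetic and of set theory. The cardinality bound in 1.1 cannot be dropped. The field $\mathbb Q^\omega/\mathcal U$ has size $2^{\aleph_0}$, and its ultrapower by $\mathcal W$ is the ultrapower of $\mathbb Q$ by $\mathcal W\otimes\mathcal U\not\cong\mathcal W$.

**1.4 Notation.** Define increasing sequences of integers by recursion:
$$H_m=5(m+1)\prod_{j<m}X_j^{\,j},\qquad w_m=(2H_m)^{m+2},\qquad B_m=w_m^{100},$$
$$\kappa_m=(2^{H_m}B_m)^{(m+1)H_m},\qquad K_m=\kappa_m^{10},\qquad L_m=2^{(m+1)H_m},\qquad X_m=K_m^{10^{L_m}}.$$
An integer is identified with the set of its predecessors, and $\Omega=\prod_mX_m$. For nonempty $C\subseteq X_m$ put
$$\delta(C)=1+\log_{K_m}(X_m/|C|),\qquad \operatorname{rk}C=L_m-\log_{10}\delta(C).$$
Then $\operatorname{rk}X_m=L_m$, and singletons have negative rank. Passing to a subset of size at least $|C|/K_m$ lowers the rank by at most 1.

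**1.5 Definition.** Let $S$ be a countable set of ordinals. A point $x\in\Omega^S$ has an entry $x_\xi(m)$ at each *position* $(m,\xi)$, with *level* $m$ and *coordinate* $\xi$. We write:

- $x{\restriction}m$ for its part at levels below $m$;
- $x|S'$ for its part at coordinates in $S'$;
- $x[m,\xi]$ for its part at levels $\le m$ and coordinates $<\xi$.

A *prism* $P$ on $S$ consists of two things.

1. Finite sets $A_0\subseteq A_1\subseteq\cdots$ with union $S$ and $|A_m|\le m$. The position $(m,\xi)$ is *active* if $\xi\in A_m$.
2. For each position, a *rule* assigning to each $x$ a nonempty set $C_{m,\xi}(x)\subseteq X_m$. This set depends only on $x[m,\xi]$, and is a singleton if the position is not active.

The *body* $[P]$ is the set of $x$ with $x_\xi(m)\in C_{m,\xi}(x)$ at every position. Rules which agree on $[P]$ are identified. The rule at the least coordinate is constant at each level, which will be essential in §2.

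The rules can be obeyed one position at a time, in lexicographic order. So any assignment which obeys them on an initial segment of the positions extends to a point of $[P]$. The same holds for an assignment on an initial segment of the coordinates.

The members of $P(m)=\{x{\restriction}m:x\in[P]\}$ are the *pasts* at level $m$. A past is determined by its active entries, so $|P(m)|\le H_m$. Hence $[P]$ is compact. A map from $[P]$ to a discrete set is continuous exactly when it depends only on $x{\restriction}m$ for some $m$.

A *shrinking* of $P$ has the same active positions, and rules $C'_{m,\xi}(x)\subseteq C_{m,\xi}(x)$. It is *by a factor at most $f_m$* if always $|C'_{m,\xi}(x)|\ge|C_{m,\xi}(x)|/f_m$. It *loses at most $j$* if always $\operatorname{rk}C'_{m,\xi}(x)\ge\operatorname{rk}C_{m,\xi}(x)-j$. It is *bounded* if it loses at most $j$ for some $j<\omega$.

**1.6 The model.** Our extension will have the following property, in which $\omega_1$ is discrete.

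> $(\star)$ For every function $F:\Omega\to\omega_1^\omega$ there are a prism $P$ on a nonzero countable ordinal and a continuous $G:[P]\to\omega_1^\omega$ such that:
>
> - the rules of $P$ at active positions give sets of rank at least 1;
> - the body of every bounded shrinking of $P$ contains a point $x$ with $F(x_0)=G(x)$.

By coding, $(\star)$ applies to functions into any product $\prod_kY_k$ with $|Y_k|\le\aleph_1$. Theorem 1.1 follows from the next two propositions.

**1.7 Proposition.** *Any model of $(\star)$ and $2^{\aleph_0}=\aleph_2$ satisfies the conclusion of 1.1.*

**1.8 Proposition.** *Under CH there is a forcing notion with the properties listed in the first paragraph of 1.1 which forces $(\star)$.*

These are proved in §2 and §3. We first give three lemmas on shrinking.

**1.9 Lemma.** *Colour $P(m+1)$ with $b$ colours. There is a shrinking which alters only the rules at level $m$, by a factor at most $b^{H_m}$, and in which the colour of $x{\restriction}(m+1)$ is determined by $x{\restriction}m$.*

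*Proof.* Let $\xi_1<\dots<\xi_f$ list $A_m$. A member of $P(m+1)$ is given by a past $s\in P(m)$ and the entries $v_1,\dots,v_f$ at these coordinates. We treat $i=f,\dots,1$ in turn, assuming that the colour is already determined by $s,v_1,\dots,v_i$.

Fix a possible value $a$ of $x[m,\xi_i]$. It includes $v_1,\dots,v_{i-1}$. Call $s\in P(m)$ *compatible* with $a$ if it agrees with $a$ on the coordinates below $\xi_i$. After any such $s$, the rules allow $v_1,\dots,v_{i-1}$ followed by any $v\in C_{m,\xi_i}(a)$.

So each $v$ defines a function from the compatible pasts to the colours. There are at most $b^{H_m}$ such functions. Keep those $v$ which give a most frequent one. The colour is now determined by $s,v_1,\dots,v_{i-1}$. ∎

**1.10 Lemma.** *Let $g_k:[P]\to Y_k$ be continuous maps to finite sets. Suppose that $\ell(k)\ge k$ and $\prod_{\ell(k)<m}|Y_k|\le b_m$. Then $P$ has a shrinking by a factor at most $b_m^{H_m}$ on whose body each $g_k$ depends only on $x{\restriction}(\ell(k)+1)$.*

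*Proof.* Fix $j$, and choose $M$ so that $g_0,\dots,g_j$ depend only on $x{\restriction}M$. For $m=M-1,\dots,0$ apply 1.9 to the colouring $(g_k:k\le j,\ \ell(k)<m)$. At that stage this colouring depends only on $x{\restriction}(m+1)$. We obtain a shrinking which works for $k\le j$.

At each level there are only finitely many ways to shrink the rules, and the requirement for a given $k$ concerns finitely many levels. So König's lemma gives a shrinking which works for all $k$. ∎

For $s\in P(m)$ define a distribution $\nu_s$ on $P(m+1)$ as follows. Start from $s$, and choose $v_1,\dots,v_f$ in this order, each uniformly from the set given by its rule.

**1.11 Lemma.** *Suppose $Z_m\subseteq P(m+1)$ and $\nu_s(Z_m)<(2H_m)^{-m}$ for all $m$ and all $s\in P(m)$. Then $P$ has a shrinking by a factor at most 2 whose body contains no $x$ with $x{\restriction}(m+1)\in Z_m$ for some $m$.*

*Proof.* In the notation of 1.9, delete $v$ from $C_{m,\xi_i}(a)$ if, for some $s$ compatible with $a$,
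$$\nu_s(Z_m\mid v_1,\dots,v_{i-1},v)>2H_m\,\nu_s(Z_m\mid v_1,\dots,v_{i-1}).$$
By Markov's inequality each $s$ deletes at most a fraction $1/(2H_m)$ of the set, so at least half remains. A surviving outcome satisfies
$$\nu_s(Z_m\mid v_1,\dots,v_f)\le(2H_m)^m\nu_s(Z_m)<1,$$
and so lies outside $Z_m$. ∎

## §2. Isomorphisms of ordered fields

Assume $(\star)$ and $2^{\aleph_0}=\aleph_2$. Let $\Phi:E\to E'$ be as in 1.1, where $E$ and $E'$ denote the two ultraproducts. We use the same letter for a sequence and its class, and write $\Phi(a)(k)$ for the $k$-th term of a chosen representative.

The plan is to use $(\star)$ to confine $\Phi(a)(k)$, up to a small error, to a short list which depends on a single term of $a$. This identifies the ultrafilter. The field operations then reduce the list to one element.

**2.1 Lemma.** *Let $C\subseteq X_m$ have rank at least 1. There are integers $p\ge0$ and $\lambda\ge1$ such that the intervals*
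$$J=[p,p+K_m\lambda),\qquad J(c)=[p+c\lambda,p+(c+1)\lambda)\quad(c<K_m)$$
*have the following properties.*

*(a) $\operatorname{rk}(C\cap J)\ge\operatorname{rk}C-1$.*

*(b) If $C'\subseteq C\cap J$ and $|C'|\ge2|C\cap J|/\kappa_m$, then the set*
$$D(C')=\{c<K_m:|C'\cap J(c)|\ge|C'|/(2K_m)\}$$
*has at least $\kappa_m^8$ elements.*

*Proof.* Omit the subscript $m$, and put $\delta_0=\delta(C)-1$. For $0\le i\le10^L$, divide $X$ into $K^i$ intervals of equal length. Among all these intervals choose $J$, of depth $i$ say, maximizing $|C\cap J|K^{0.9i}$. Then
$$XK^{-\delta_0-0.9i}\le|C\cap J|\le XK^{-i}.$$
Hence $i\le10\delta_0<10^L$, so $J$ divides into $K$ intervals $J(c)$. Also $\delta(C\cap J)\le1+10\delta_0\le10\delta(C)$, which gives (a).

By maximality, $|C\cap J(c)|\le\kappa^{-9}|C\cap J|$ for every $c$. The intervals $J(c)$ with $c\in D(C')$ contain at least half of $C'$, hence at least $|C\cap J|/\kappa$ points. This gives (b). ∎

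**2.2 Lemma.** *Let $D\subseteq K_m$ with $|D|\ge\kappa_m^8$, and let $0\le t\le1$ in some ordered field. There are $c_1,c_2,c_3,c_4\in D$ with*
$$c_3-c_4\ge\kappa_m^5,\qquad |t(c_3-c_4)-(c_1-c_2)|<1.$$

*Proof.* Choose $D'\subseteq D$ with $\kappa_m^3$ elements at mutual distance at least $\kappa_m^5$. There are more than $2K_m$ pairs $(c,c')\in D\times D'$, and each sum $c+tc'$ lies in $[0,2K_m)$. So two distinct pairs $(c_2,c_3)$ and $(c_1,c_4)$ give sums differing by less than 1. Necessarily $c_3\ne c_4$, and we may suppose $c_3>c_4$. ∎

Given a one-to-one map $\mu:\omega\to\omega$ and a sequence of integers $a=(a_m)$, let $\hat a\in E$ be the class of $(a_{\mu(n)})_n$. Put $\kappa'=\Phi(\hat\kappa)$, with a representative satisfying $\kappa'(k)\ge18$ for all $k$.

**2.3 Lemma.** *Suppose we are given $\mu$, a map $\ell:\omega\to\omega$, and sets $D_m\subseteq K_m$ of size at least $\kappa_m^8$. Suppose also that $S_k(c)\subseteq E'_k$, for $c\in D_{\ell(k)}$, are sets of size at most $s_k<\omega$ such that, for every $c\in\prod_mD_m$,*
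$$\Phi(\hat c)(k)\text{ is within 2 of a member of }S_k(c_{\ell(k)})\text{ for $\mathcal W$-most }k.\tag{2}$$
*Then there are $h:\omega\to\omega$ and sets $T_k(t)\subseteq E'_k$ of size at most $s_k^4$, with $\bigcup_tT_k(t)$ finite, such that for every sequence $a$ with $0\le a(n)\le1$ in $E_n$,*
$$\Phi(a)(k)\text{ is within }\kappa'(k)^{-4}\text{ of a member of }T_k(a(h(k)))\text{ for $\mathcal W$-most }k.\tag{3}$$

*Proof.* Let $c_i^m(t)$ be chosen for $D_m$ and $t$ by 2.2. If $\ell(k)=\mu(n)$, put $h(k)=n$ and
$$T_k(t)=\Big\{\frac{u_1-u_2}{u_3-u_4}:u_i\in S_k\big(c_i^{\ell(k)}(t)\big),\ u_3\ne u_4\Big\}.$$
If $\ell(k)$ is not in the range of $\mu$, put $h(k)=0$ and use the same formula with $0$ in place of $t$ on the right.

Given $a$, define sequences $c_1,\dots,c_4$. The $m$-th term of $c_i$ is $c_i^m(a(n))$ if $m=\mu(n)$, and $c_i^m(0)$ if there is no such $n$. The inequalities of 2.2 hold in $E$ for $a$ and the $\hat c_i$.

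Apply $\Phi$ to these inequalities and use (2). For $\mathcal W$-most $k$ we get $u_i\in S_k(c_i(\ell(k)))$ with
$$|\Phi(a)(k)(u_3-u_4)-(u_1-u_2)|\le9,\qquad u_3-u_4\ge\kappa'(k)^5-4\ge\kappa'(k)^5/2.$$
Dividing gives an error of at most $18\kappa'(k)^{-5}\le\kappa'(k)^{-4}$. ∎

In 2.4–2.6 we assume that all $E_n$ and $E'_k$ are archimedean.

**2.4 Proposition.** *Let $b\in E'$ be positive. There are $h:\omega\to\omega$, positive reals $\varepsilon_k\le B_k^{-4}$ with $\varepsilon/\mathcal W\le1/b$, and sets $T_k(t)\subseteq\mathbb R$ of size at most $\varepsilon_k^{-1/10}$, with the following property.*

*For every sequence $a$ with $a(n)\in[0,1]\cap E_n$, and for $\mathcal W$-most $k$, the number $\Phi(a)(k)$ is within $\varepsilon_k$ of a member of $T_k(a(h(k)))$.*

*Proof.* As $\Phi$ is onto, we can choose $\mu$ growing so fast that $\kappa'>b$ and $\kappa'(k)>B_k$ for $\mathcal W$-most $k$. Changing the representative, we may assume the latter for all $k$. Define $\ell(k)\ge k$ by
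$$B_{\ell(k)}<\kappa'(k)^{10}\le B_{\ell(k)+1}.$$
It suffices to establish (2) with $s_k=w_{\ell(k)}$. Indeed $w_{\ell(k)}<\kappa'(k)^{1/10}$, so 2.3 then gives the proposition with $\varepsilon_k=\kappa'(k)^{-4}$.

*Choice of the sets $D_m$.* Apply $(\star)$ to $F(x)(k)=\lfloor\Phi(\hat x)(k)\rfloor$, obtaining $P$ and an integer-valued $G$. Let $m_0$ be the first level at which coordinate 0 is active. We ignore the finitely many $m<m_0$, and the finitely many $k$ with $\ell(k)<m_0$, making arbitrary choices there.

The rule at $(m,0)$ is a fixed set $C_m$. Take $p_m,\lambda_m,J_m$ for it from 2.1, and let $P_1$ be the result of replacing each $C_m$ by $C_m\cap J_m$. Put $p'=\Phi(\hat p)$ and $\lambda'=\Phi(\hat\lambda)$, with $\lambda'(k)\ge1$. Define
$$g_k(x)=\Big\lfloor\frac{G(x)(k)-p'(k)}{\lambda'(k)}\Big\rfloor,$$
replacing this by the nearer endpoint if it falls outside $[0,B_{\ell(k)+1}]$.

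Lemma 1.10 applies to $P_1$ with $b_m=(2B_m)^m$, and $b_m^{H_m}\le\kappa_m/2$. It gives a shrinking $P_2$ on which $g_k$ depends only on $x{\restriction}(\ell(k)+1)$. Let $C'_m$ be the rule of $P_2$ at $(m,0)$, and put $D_m=D(C'_m)$. By 2.1(b), $|D_m|\ge\kappa_m^8$.

*Choice of the lists.* For $s\in P_2(m)$ and $c\in D_m$, let $\nu_{s,c}$ be the distribution $\nu_s$ computed after replacing $C'_m$ by $C'_m\cap J_m(c)$. For $\ell(k)=m$ put
$$S_k(c)=\{v:\nu_{s,c}(g_k=v)\ge(2H_m)^{-m-1}\text{ for some }s\in P_2(m)\}.$$
This set has at most $H_m(2H_m)^{m+1}\le w_m$ elements.

*Verification of (2).* Suppose that $c\in\prod D_m$ violates (2) at all $k$ in some set $Z\in\mathcal W$. Let $P_3$ be obtained from $P_2$ by replacing each $C'_m$ by $C'_m\cap J_m(c_m)$. Let $Z_m\subseteq P_3(m+1)$ be the event that
$$|g_k-\Phi(\hat c)(k)|\le2\quad\text{for some }k\in Z\text{ with }\ell(k)=m.$$
There are at most $m+1$ such $k$. For each of them at most five values of $g_k$ are involved, and none lies in $S_k(c_m)$. Hence for $s\in P_3(m)$,
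$$\nu_{s,c_m}(Z_m)\le5(m+1)(2H_m)^{-m-1}<(2H_m)^{-m}.$$

By 1.11 there is a shrinking $P_4$ of $P_3$ which avoids every $Z_m$. The four successive shrinkings lose at most $1,1,2,1$. So by $(\star)$ there is $x\in[P_4]$ with $F(x_0)=G(x)$.

Now $x_0(m)\in J_m(c_m)$ for all $m\ge m_0$, so $\hat c\le(\hat x_0-\hat p)/\hat\lambda<\hat c+1$. Applying $\Phi$,
$$\Phi(\hat c)\le\frac{\Phi(\hat x_0)-p'}{\lambda'}<\Phi(\hat c)+1.$$
We have $\lambda'\ge1$ and $0\le\Phi(\hat c)\le(\kappa')^{10}$. It follows that $|g_k(x)-\Phi(\hat c)(k)|\le2$ for $\mathcal W$-most $k$. This contradicts the choice of $P_4$. ∎

**2.5 Lemma.** *The map $h$ of 2.4 satisfies $h(\mathcal W)=\mathcal U$.*

*Proof.* Otherwise there is $A\in\mathcal U$ with $h^{-1}(A)\notin\mathcal W$. Each $a\in[0,1]$ in $E$ has a representative vanishing outside $A$. So $\Phi(a)(k)$ is within $\varepsilon_k$ of $T_k(0)$ for $\mathcal W$-most $k$.

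The $\varepsilon_k$-neighbourhood of $T_k(0)$ has length at most $2\varepsilon_k^{9/10}<1$. Choose a rational $y(k)\in[0,1]$ outside it. Then $y$ is not in the range of $\Phi$, a contradiction. ∎

**2.6 Proposition.** *If $\mathcal U=\mathcal W$, then $\Phi(a)=a$ in $\mathbb R^\omega/\mathcal U$ for all $a\in E$.*

*Proof.* We work in $\mathbb R^\omega/\mathcal U$. *Internal* objects are those given by ultraproducts, and by Łoś' theorem we may count and average over internal finite sets as usual.

By 2.4, 2.5 and (1), there are arbitrarily small infinitesimals $\varepsilon>0$ with the following property. There is an internal map $a\mapsto T(a)$, with $|T(a)|\le\varepsilon^{-1/10}$, such that $\Phi(a)$ is within $\varepsilon$ of $T(a)$ for all $a\in[0,1]\cap E$.

Fix such an $\varepsilon$ and put $\eta=\sqrt\varepsilon$. Choose a nonstandard integer $N$ with $1/N\le\varepsilon$ and $\Phi(1/N)\le\varepsilon$. Let $\Gamma=\{j/N:0\le j<N\}$, a group under addition $\oplus$ modulo 1.

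*Step 1: choosing two parameters.* Call $t\in[0,1]$ *ambiguous for* $(a,e)\in\Gamma^2$ if there are $d,d'\in T(a)$ and $s,s'\in T(e)$ with
$$|d-d'|\ge\eta,\qquad|t(d-d')-(s-s')|\le6\varepsilon.$$
For a given pair, the ambiguous $t$ form an internal finite union of closed intervals. Their total length is at most $\varepsilon^{-4/10}\cdot12\varepsilon/\eta=12\varepsilon^{1/10}$. By averaging, some nonstandard rational $t\in(0,1)$ is ambiguous for at most a quarter of the pairs. Put $u=\Phi^{-1}(t)$.

For $a,v\in\Gamma$ let $e(a,v)=(\lfloor Nua\rfloor/N)\oplus v$. Then
$$ua+v=e(a,v)+i(a,v)+\theta,\qquad i(a,v)\in\{0,1\},\quad0\le\theta<1/N.\tag{4}$$
For each $a$, the map $v\mapsto e(a,v)$ permutes $\Gamma$. So we can fix $v$ such that the internal set
$$\Gamma_0=\{a\in\Gamma:t\text{ is not ambiguous for }(a,e(a,v))\}$$
has at least $3N/4$ elements.

*Step 2: an internal approximation to $\Phi$.* Call $d\in T(a)$ a *candidate* if $td+\Phi(v)-i(a,v)$ is within $3\varepsilon$ of $T(e(a,v))$. This is an internal condition, since $\Phi(v)$ is one fixed parameter.

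Applying $\Phi$ to (4) shows that any $d\in T(a)$ within $\varepsilon$ of $\Phi(a)$ is a candidate. For $a\in\Gamma_0$, any two candidates differ by less than $\eta$. Thus the least candidate $f_0(a)$ is an internal function on $\Gamma_0$ with $|f_0(a)-\Phi(a)|\le2\eta$.

Every $a\in\Gamma$ is $a_1+a_2-i$ for some $a_1,a_2\in\Gamma_0$ and $i\in\{0,1\}$, which we choose internally. Putting $f(a)=f_0(a_1)+f_0(a_2)-i$, we obtain an internal function with $|f(a)-\Phi(a)|\le4\eta$ on all of $\Gamma$.

*Step 3: doubling.* The internal function $|f(a)-a|$ attains a maximum $\rho$ on $\Gamma$, say at $a$. Since
$$\Phi(a\oplus a)-(a\oplus a)=2(\Phi(a)-a),$$
we get $2(\rho-4\eta)\le\rho+4\eta$, that is, $\rho\le12\eta$. So $|\Phi(a)-a|\le16\eta$ on $\Gamma$. By monotonicity, $|\Phi(a)-a|\le17\eta$ on $[0,1]\cap E$.

As $\eta$ can be taken arbitrarily small, $\Phi$ is the identity on $[0,1]\cap E$, and hence on $E$. ∎

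We return to the general case. Let $O\subseteq E$ and $O'\subseteq E'$ be the ultraproducts of the rings of finite elements of the factors.

**2.7 Proposition.** *$\Phi(O)=O'$.*

*Proof.* The elements $\hat\kappa$, as $\mu$ varies, are cofinal in the convex ring $O$. By symmetry it therefore suffices to show that $\kappa'=\Phi(\hat\kappa)\in O'$ for every $\mu$.

Suppose not. Then $\kappa'(k)$ is infinite in $E'_k$ for all $k$ in some $Z\in\mathcal W$. For these $k$ the field $E'_k$ is nonarchimedean, so $|E'_k|\le\aleph_1$. Apply $(\star)$ to $F(x)=(\Phi(\hat x)(k))_{k\in Z}$. By compactness, $G(x)(k)$ ranges over a finite set $Y_k\subseteq E'_k$.

Define $C_m,J_m,p',\lambda'$ as in 2.4, and let $D_m=D(C_m\cap J_m)$. For $c\in\prod D_m$, replacing each $C_m$ by $C_m\cap J_m(c_m)$ is a bounded shrinking. So there is $x$ with $F(x_0)=G(x)$ and $x_0(m)\in J_m(c_m)$ for almost all $m$. Hence $\Phi(\hat c)(k)$ is within 1 of the finite set $(Y_k-p'(k))/\lambda'(k)$ for $\mathcal W$-most $k$.

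Thus (2) holds with $\ell(k)=k$ and with lists independent of $c$. By 2.3 there are finite sets $T_k\subseteq E'_k$ such that, for every $a\in[0,1]$ in $E$, the element $\Phi(a)(k)$ is infinitesimally close to a member of $T_k$ for $\mathcal W$-most $k$. But for each $k$ there is a rational $y(k)\in[0,1]$ which is not infinitesimally close to any member of $T_k$. So $y$ is not in the range of $\Phi$, a contradiction. ∎

**2.8 Proof of 1.7.** First suppose that all the fields are archimedean. Applying 2.4 and 2.5 to $\Phi$ and $\Phi^{-1}$, we get $h$ and $h'$ with $h(\mathcal W)=\mathcal U$ and $h'(\mathcal U)=\mathcal W$. By (1), $h'\circ h$ is the identity on a set in $\mathcal W$, and $h$ is one-to-one there.

So $a\mapsto a\circ h$ identifies $E$ with $\prod_kE_{h(k)}/\mathcal W$. After this identification $\Phi$ is the identity, by 2.6. Thus $\prod E_{h(k)}/\mathcal W$ and $\prod E'_k/\mathcal W$ are the same subfield of $\mathbb R^\omega/\mathcal W$. It follows that $E_{h(k)}=E'_k$ for $\mathcal W$-most $k$.

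In general, by 2.7, $\Phi$ induces an isomorphism between the ordered residue fields of $O$ and $O'$. These are $\prod\operatorname{st}(E_n)/\mathcal U$ and $\prod\operatorname{st}(E'_k)/\mathcal W$, so the archimedean case gives $h$ and (i). If the $E_n$ are archimedean, then $O=E$, hence $O'=E'$, and $\mathcal W$-most $E'_k$ are archimedean. This gives (ii). ∎

## §3. The forcing

We work in a model $V$ of CH. Stronger conditions are larger.

**3.1 Definition.** A condition $p\in\mathbb P$ consists of:

1. a prism on a countable set $S^p\subseteq\omega_2$, whose body and sets of pasts are written $[p]$ and $p(m)$;
2. a *trunk length* $n^p$, with $A_m=\emptyset$ for $m<n^p$;
3. for each active position, an interval $I_{m,\xi}=[d,e]$ with rational endpoints, such that $0\le d\le e-1$ and $\operatorname{rk}C_{m,\xi}(x)\ge e$ for all $x\in[p]$.

Let $\|p\|_m$ be the least of the numbers
$$m/|A_m|\qquad\text{and}\qquad H_m^{-1}\log_2(\text{length of }I_{m,\xi})\quad(\xi\in A_m),$$
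or $\infty$ if $A_m=\emptyset$. We require $\|p\|_m\to\infty$.

We put $q\ge p$ if:

- $S^q\supseteq S^p$ and $n^q\ge n^p$;
- $x|S^p\in[p]$ for all $x\in[q]$;
- every position active in $p$ at a level $\ge n^q$ is active in $q$, and its interval in $q$ is a subinterval of its interval in $p$.

In this situation $C^q_{m,\xi}(x)\subseteq C^p_{m,\xi}(x|S^p)$ for $\xi\in S^p$ and $x\in[q]$. Since singletons have negative rank, a position with $\xi\in S^p$ which is active in $q$ is also active in $p$.

**3.2 Basic operations.**

(a) For $n\ge n^p$ and $s\in p(n)$, let $p^s$ have trunk length $n$ and body $\{x\in[p]:x{\restriction}n=s\}$. It keeps the active positions and intervals of $p$ from level $n$ on.

For fixed $n$, the finitely many $p^s$ are predense above $p$. Indeed, if $q\ge p$ and $t$ is a past of $q$ at a sufficiently high level, then $q^t$ extends one of them.

Any coordinate can be added to a condition: give it the value 0 below some large level, and the rule $X_m$ and interval $[0,L_m]$ from that level on. So $\mathbb P$ adds a generic point $\dot x\in\Omega^{\omega_2}$, and each $p$ forces $\dot x|S^p\in[p]$.

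(b) Write $q\ge_np$ if $q\ge p$, $n^q=n^p\le n$, and below level $n$ the following hold: the active positions and intervals are unchanged, the coordinates in $S^p$ keep their rules, and the other coordinates have constant values. We then identify $q(n)$ with $p(n)$.

Suppose $p_{i+1}\ge_{n_i}p_i$, where $n_i$ is strictly increasing. Suppose also that $\|p_{i+1}\|_m\ge N_i$ for $m\ge n_i$, where $N_i\to\infty$. The data at each position are eventually constant. They define a condition $q$, the *fusion* of the sequence, with $q\ge_{n_i}p_i$ for all $i$.

(c) Suppose that the intervals of $p$ at levels $\ge n$ have length at least 2. Let $\operatorname{half}_n(p)$ be the result of replacing each of them by its upper half. This lowers the norms at those levels by at most $1/H_n$.

If all intervals of $p$ have length at least 2, then any shrinking of $p$ by a factor at most $K_m$ becomes an extension of $p$ when the right endpoints are lowered by 1.

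(d) A condition $p$ *essentially decides* a name $\tau$ for an ordinal if, for some $n$, each $p^s$ with $s\in p(n)$ decides $\tau$. This property passes to extensions.

**3.3 Lemma.** *Let $s\in q(n)$ with $n\ge n^q$, and let $r\ge q^s$ with $n^r=n$. There is $q'\ge_nq$ with $(q')^s=r$, whose active positions and intervals at levels $\ge n$ are those of $r$.*

*Proof.* Put $S^{q'}=S^r$. Below level $n$ keep $q$, and give the new coordinates the constant values they have in $r$.

At a position $(m,\xi)$ with $m\ge n$, use the rule of $r$ if $x[m,\xi]=y[m,\xi]$ for some $y\in[r]$. Otherwise use the rule of $q$ if $\xi\in S^q$. If $\xi\notin S^q$, use $X_m$ or $\{0\}$, according as the position is active or not.

The new rules depend only on $x[m,\xi]$, and on $S^q$ they are contained in those of $q$. The rank requirements hold because the right endpoints of $r$ are at most those of $q$, and at most $L_m$. By induction on positions, the points of $[q']$ with past $s$ are exactly the points of $[r]$. ∎

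**3.4 Lemma.** *Let $\tau$ be a name for an ordinal. Suppose $n\ge n^p$ and $\|p\|_m\ge N\ge2$ for $m\ge n$. There is $q\ge_np$, with $\|q\|_m\ge N-1$ for $m\ge n$, such that for each $s\in q(n)$:*

$(\dagger)$ *If some $r\ge q^s$ with $n^r=n$ essentially decides $\tau$, then $q^s$ essentially decides $\tau$.*

*Proof.* List $p(n)$ as $s_1,\dots,s_j$, where $j\le H_n$. We construct $p=q_0\le_nq_1\le_n\dots\le_nq_j=q$, with $\|q_i\|_m\ge N-i/H_n$ for $m\ge n$.

If no extension of $\operatorname{half}_n(q_{i-1})^{s_i}$ with trunk length $n$ essentially decides $\tau$, put $q_i=\operatorname{half}_n(q_{i-1})$. Then $(\dagger)$ will hold vacuously for $s_i$.

Otherwise let $r$ be such an extension. Choose $n'>n$ so that $\|r\|_m\ge N$ for $m\ge n'$, and so that $r^t$ decides $\tau$ for each $t\in r(n')$. Form $r'$ by two changes at the levels in $[n,n')$:

- Make the coordinates outside $S^{q_{i-1}}$ inactive, replacing each of their sets by the singleton of its least element.
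- At each remaining active position, restore the left endpoint of the interval to its value in $q_{i-1}$.

At these levels $r'$ has the same active positions as $q_{i-1}$. Its intervals are at least half as long as those of $q_{i-1}$, because the intervals of $r$ lay in their upper halves. Thus $r'\ge q_{i-1}^{s_i}$, and $\|r'\|_m\ge N-i/H_n$ for $m\ge n$.

For $t\in r'(n')$ we have $(r')^t=r^t$, so $r'$ essentially decides $\tau$. Apply 3.3 to get $q_i\ge_nq_{i-1}$ with $q_i^{s_i}=r'$. Then $q^{s_i}$ will essentially decide $\tau$. ∎

**3.5 Lemma.** *Under the hypotheses of 3.4, there is $q\ge_np$ which essentially decides $\tau$ and has $\|q\|_m\ge N-1$ for $m\ge n$.*

*Proof.* Let $p_0=p$ and $n_0=n$. Given $p_i$ with norms at least $N+i$ from level $n_i$ on, obtain $p_{i+1}$ by 3.4 at level $n_i$. Then choose $n_{i+1}>n_i$ from which the norms of $p_{i+1}$ are at least $N+i+1$. The fusion $q$ has the required norms, and satisfies $(\dagger)$ at every level $n_i$.

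Call $t\in q(n_i)$ *good* if $q^t$ essentially decides $\tau$, and *bad* otherwise. Extensions of good pasts are good. It suffices to show that every $s\in q(n_0)$ is good. Suppose that $s$ is bad.

Fix $i$ and colour the pasts of $q^s$ at level $n_i$ as good or bad. Apply 1.9 at the levels $n_i-1,\dots,n_0$. This gives a shrinking of $q^s$, by a factor at most $2^{H_m}\le K_m$, all of whose pasts at level $n_i$ have the same colour. By 3.2(c) it yields an extension of $q^s$ with trunk length $n_0$. If the colour were good, this extension would essentially decide $\tau$, contrary to $(\dagger)$ for $s$. So the colour is bad.

By König's lemma, as in 1.10, there is a single such shrinking whose pasts at all the levels $n_i$ are bad. Let $r\ge q^s$ be the corresponding condition, and let $r'\ge r$ decide $\tau$. Choose $n_i\ge n^{r'}$ and $t'\in r'(n_i)$, and put $t=t'|S^q$.

Then $t$ is a past of $r$, so it is bad. But $(r')^{t'}$ extends $q^t$, has trunk length $n_i$, and decides $\tau$. This contradicts $(\dagger)$ for $t$. ∎

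**3.6 Corollary.** *Given $p$ and names $\tau_k$ $(k<\omega)$ for ordinals, there are $q\ge p$ and a continuous map $G$ on $[q]$ such that*
$$q\Vdash\tau_k=G(\dot x|S^q)(k)\quad\text{for all }k.$$
*The forcing $\mathbb P$ is proper and $\omega^\omega$-bounding.*

*Proof.* By 3.5, build a fusion sequence in which $p_{k+1}$ essentially decides $\tau_k$. The fusion $q$ gives the first assertion. It leaves finitely many values for each $\tau_k$, which gives bounding.

For properness, let the $\tau_k$ list the names for ordinals in a countable elementary submodel containing $p$, and choose each $p_k$ in that submodel. ∎

For $\alpha<\omega_2$, let $p|\alpha$ be the restriction of $p$ to the coordinates below $\alpha$, with the same trunk length. It is a condition, and $p\ge p|\alpha$. Substituting a point $z\in[p|\alpha]$ into the remaining rules gives a prism on $S^p\setminus\alpha$, the *fibre* of $p$ over $z$.

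**3.7 Lemma.** *Let $r\ge p|\alpha$ with $S^r\subseteq\alpha$, and let $j<\omega$. For each $z\in[r]$ let $Q_z$ be a shrinking, losing at most $j$, of the fibre of $p$ over $z|(S^p\cap\alpha)$. Suppose that $Q_z(m+1)$ depends only on $z{\restriction}(m+1)$. Then there is $q\ge p,r$ with*
$$[q]\subseteq\{z^\frown x:z\in[r],\ x\in[Q_z]\}.$$

*Proof.* Use the rules and intervals of $r$ below $\alpha$. From $\alpha$ on, use the rules of $Q_z$, and the intervals of $p$ with their right endpoints lowered by $j$. By hypothesis, each rule depends only on entries it is allowed to use.

The norms of $p$ and $r$ tend to infinity. So from some level $n\ge n^r$ on, there are at most $m$ active positions at level $m$, and all intervals have length at least 1. The new norms also tend to infinity. Fix one past at level $n$ and take trunk length $n$. This defines the required condition. ∎

**3.8 Proof of 1.8.** By CH, there are only $\aleph_1$ conditions with coordinates below any given $\beta<\omega_2$. So $|\mathbb P|=\aleph_2$. By Fodor's lemma, for any conditions $p_\alpha$ indexed by the $\alpha<\omega_2$ of cofinality $\omega_1$, the restriction $p_\alpha|\alpha$ is constant on a stationary set.

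Take $\alpha<\beta$ in this set with $S^{p_\alpha}\subseteq\beta$. Then $p_\alpha\ge p_\beta|\beta$, and 3.7, with trivial shrinkings, shows that $p_\alpha$ and $p_\beta$ are compatible. This proves the $\aleph_2$-chain condition. Together with properness, it shows that cardinals are preserved.

By density the reals $\dot x_\xi$ are pairwise distinct, and by 3.6 there are at most $\aleph_2$ reals. Thus $2^{\aleph_0}=\aleph_2$ is forced.

It remains to prove $(\star)$. Suppose $p\Vdash\dot F:\Omega\to\omega_1^\omega$. For each $\alpha>\sup S^p$ of cofinality $\omega_1$, use 3.6 to choose $p_\alpha\ge p$ with $\alpha\in S^{p_\alpha}$, and a continuous $G_\alpha:[p_\alpha]\to\omega_1^\omega$, such that
$$p_\alpha\Vdash\dot F(\dot x_\alpha)=G_\alpha(\dot x|S^{p_\alpha}).\tag{5}$$
By Fodor's lemma and CH there is a stationary set $\Sigma$ on which:

- $p_\alpha|\alpha$ is a fixed condition $r$, necessarily extending $p$;
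- the pairs $(p_\alpha,G_\alpha)$ correspond under the order isomorphisms between the sets $S^{p_\alpha}$.

Let $\gamma$ be the common order type of $S^{p_\alpha}\setminus\alpha$. We identify this set with $\gamma$, so that $\alpha$ becomes coordinate 0. Let $\dot P$ name the fibre of $p_\alpha$ over $\dot x|S^r$, and put $\dot G(x)=G_\alpha((\dot x|S^r)^\frown x)$. These names do not depend on $\alpha\in\Sigma$, and the active rules of $\dot P$ give sets of rank at least 1. We claim that $r$ forces $\dot P$ and $\dot G$ to be as required in $(\star)$.

Let $r_1\ge r$ force that $\dot Q$ is a shrinking of $\dot P$ losing at most $j$. Code the members of $\dot Q(k+1)$ by their active entries. Then $\dot Q(k+1)$ is coded by an element of a fixed finite set in $V$, of size at most $2^{H_{k+1}}$.

By 3.6 we may assume that these codes are continuous functions of $\dot x|S^{r_1}$. By lengthening the trunk, we may also assume that all intervals of $r_1$ have length at least 2. Apply 1.10 with $\ell(k)=k$ and $b_m=2^{mH_m}$, noting that $b_m^{H_m}\le K_m$. By 3.2(c) we get $r_2\ge r_1$ on whose body the $k$-th code depends only on the levels $\le k$.

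For each $z\in[r_2]$, the resulting codes describe a shrinking $Q_z$ of the fibre over $z|S^r$ which loses at most $j$. Indeed, the part of this assertion concerning levels $\le k$ involves only $z{\restriction}(k+1)$. It is forced by $r_2^{\,z\restriction n}$ for large $n$, and is therefore true.

Now choose $\alpha\in\Sigma$ with $S^{r_2}\subseteq\alpha$, and apply 3.7 to $p_\alpha$, $r_2$ and the $Q_z$. The resulting condition extends $r_1$. It forces that $x=\dot x|(S^{p_\alpha}\setminus\alpha)$ lies in $[\dot Q]$, and by (5) it forces $\dot F(x_0)=\dot G(x)$. This proves the claim, and with it Proposition 1.8 and Theorem 1.1. ∎

## References

[BLR] M. Blum, M. Luby and R. Rubinfeld, Self-testing/correcting with applications to numerical problems, *J. Comput. System Sci.* **47** (1993), 549–595.

[CN] W. W. Comfort and S. Negrepontis, *The Theory of Ultrafilters*, Springer, 1974.

[CP] K. Ciesielski and J. Pawlikowski, *The Covering Property Axiom, CPA*, Cambridge Univ. Press, 2004.

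[Do] A. Dow, On ultra powers of Boolean algebras, *Topology Proc.* **9** (1984), 269–291.

[DT] B. De Bondt and A. Thom, A universal sofic ultraproduct group with trivial outer automorphism group, arXiv:2612.15138.

[EGH] P. Erdős, L. Gillman and M. Henriksen, An isomorphism theorem for real-closed fields, *Ann. of Math.* **61** (1955), 542–554.

[FGKS] A. Fischer, M. Goldstern, J. Kellner and S. Shelah, Creature forcing and five cardinal characteristics in Cichoń's diagram, *Arch. Math. Logic* **56** (2017), 1045–1103.

[FS] I. Farah and S. Shelah, A dichotomy for the number of ultrapowers, *J. Math. Log.* **10** (2010), 45–81.

[Go] T. Goto, Keisler's theorem and cardinal invariants, arXiv:2109.04438.

[Hy] D. H. Hyers, On the stability of the linear functional equation, *Proc. Nat. Acad. Sci. USA* **27** (1941), 222–224.

[Ke] H. J. Keisler, Ultraproducts and saturated models, *Indag. Math.* **26** (1964), 178–186.

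[KS] J. Kellner and S. Shelah, Decisive creatures and large continuum, *J. Symb. Logic* **74** (2009), 73–104.

[KSTT] L. Kramer, S. Shelah, K. Tent and S. Thomas, Asymptotic cones of finitely presented groups, *Adv. Math.* **193** (2005), 142–173.

[LT] P. Lücke and S. Thomas, Automorphism groups of ultraproducts of finite symmetric groups, *Comm. Algebra* **39** (2011), 3625–3630.

[Ro] J. Roitman, Non-isomorphic hyper-real fields from non-isomorphic ultrapowers, *Math. Z.* **181** (1982), 93–96.

[RS1] A. Rosłanowski and S. Shelah, Norms on possibilities I: forcing with trees and creatures, *Mem. Amer. Math. Soc.* **141** (1999), no. 671.

[RS2] A. Rosłanowski and S. Shelah, Measured creatures, *Israel J. Math.* **151** (2006), 61–110.

[Sh326] S. Shelah, Vive la différence I: Nonisomorphism of ultrapowers of countable models, arXiv:math/9201245.

[Sh405] S. Shelah, Vive la différence II. The Ax–Kochen isomorphism theorem, *Israel J. Math.* **85** (1994), 351–390.

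[Sh509] S. Shelah, Vive la différence III, *Israel J. Math.* **166** (2008), 61–96.
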